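\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\poly}{\operatorname{poly}}

\title{Linear-Size $\eps$-Emulators for Planar Graphs: A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an edge-weighted planar graph with $n$ vertices, $k$ of which are terminals. Chang, Krauthgamer and Tan proved that the terminal distances are preserved within factor $1+\eps$ by a planar graph of size $\tilde O(k/\eps^{O(1)})$, which can be computed deterministically in $\tilde O(n/\eps^{O(1)})$ time.

We give a short proof of their theorem that relies only on two standard planar separator theorems. Its core is an elementary lemma, valid in every graph: any $m$ shortest paths can be replaced by almost shortest paths whose union has roughly $m^{5/3}$ vertices of degree at least three. The proof also strengthens the theorem. The emulator is a minor of $G$, its size is $O(k/\eps^8)$, and the running time is $O(n/\eps^{O(1)})$, for arbitrary non-negative edge weights.
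\end{abstract}

\section{Introduction}

In \emph{vertex sparsification} one replaces a large graph by a small one that behaves in the same way on a designated set of vertices, the \emph{terminals}. Here the behavior to be kept is the shortest-path metric. Given an edge-weighted graph $G$ with terminal set $T$, a graph $G'$ with $T\subseteq V(G')$ is an \emph{$\eps$-emulator} for $G$ if
\begin{equation}\label{eq:emulator}
\dist_G(s,t)\le \dist_{G'}(s,t)\le (1+\eps)\cdot\dist_G(s,t)
\qquad\text{for all } s,t\in T.
\end{equation}
The \emph{size} of $G'$ is its number of vertices. When $G$ is planar one asks for a planar $G'$, so that planar algorithms still apply after the compression.

For $\eps=0$, size $O(k^4)$ suffices for $k$ terminals and size $\Omega(k^2)$ can be necessary~\cite{KNZ14,CO20}. For $\eps>0$, Cheung, Goranci and Henzinger~\cite{CGH16} obtained size $\tilde O(k^2/\eps^2)$ by overlaying $\tilde O(k/\eps)$ shortest paths. Chang, Krauthgamer and Tan~\cite[Theorem~1.1]{CKT22} then reached size $\tilde O(k/\eps^{O(1)})$, in deterministic time $\tilde O(n/\eps^{O(1)})$. Their proof slices the embedded graph until the terminals lie on one face. It then splits such instances recursively, with a long case analysis to cope with distances of very different magnitudes.

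The simplest alternative we know of is due to Chang and Conroy~\cite{CC25}. Their construction returns a minor, and it covers all minor-free graphs. It places portals at every distance scale in a hierarchy of separators, and detours paths along the separators recursively. For edge weights in $[1,\Phi]$, both the size and the running time carry a factor $\poly(\log\Phi)$, so it recovers the theorem of~\cite{CKT22} only for restricted weights.

\paragraph{Notation.}
Graphs are undirected, with non-negative edge weights $w$. We write $n=|V(G)|$ and $k=|T|\ge1$, and $\tilde O(x)$ stands for $x\cdot\poly\log x$. Arithmetic operations and comparisons on weights take unit time.

\subsection{Main Result}

We prove the theorem of Chang, Krauthgamer and Tan in the following stronger form.

\begin{theorem}\label{thm:main}
Let $G$ be a planar graph with $n$ vertices and $k$ terminals, and let $0<\eps<1$. Then $G$ has an $\eps$-emulator of size $O(k/\eps^8)$ that is a minor of $G$, and is therefore planar. A deterministic algorithm finds it in $O(n/\eps^{O(1)})$ time.
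\end{theorem}

For planar graphs, this also answers the question of Chang and Conroy~\cite[Remark~1.2]{CC25} of whether the dependence on $\Phi$ can be removed from their minors. We have not tried to optimize the exponent~$8$. Table~\ref{tab:bounds} lists the earlier bounds.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cccc}
Distortion & Size & Requirement & Reference\\ \hline
$1$ & $\Omega(k^2)$ & planar & \cite{KNZ14,CO20}\\
$1$ & $O(k^4)$ & minor & \cite{KNZ14}\\ \hline
$1+\eps$ & $\Omega(k/\eps)$ & minor & \cite{KNZ14}\\
$1+\eps$ & $\tilde O(k^2/\eps^2)$ & minor & \cite{CGH16}\\
$1+\eps$ & $\tilde O(k/\eps^{O(1)})$ & planar & \cite{CKT22}\\
$1+\eps$ & $k\cdot\poly(\log k,\log\Phi,1/\eps)$ & minor & \cite{CC25}\\
$1+\eps$ & $O(k/\eps^8)$ & minor & Theorem~\ref{thm:main}
\end{tabular}
\caption{Bounds on the size of emulators when the input is planar.}
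\label{tab:bounds}
\end{table}

\subsection{Technical Contributions}

Both earlier proofs aim directly at a near-linear bound. We observe that any exponent below $2$ is enough, and that such an exponent is easy to get.

\paragraph{A subquadratic bound is enough.}
An $r$-division cuts a planar graph into pieces with $r$ vertices and about $\sqrt r$ boundary vertices each. A quadratic-size emulator for the boundary of a piece saves nothing. A subquadratic one with error $\delta$ halves the piece as soon as $r\ge\poly(1/\delta)$. Pieces this small can be handled by any polynomial-time algorithm. We repeat the halving until about $k$ vertices remain (Section~\ref{sec:linear}).

\paragraph{Getting below quadratic.}
By the argument of~\cite{CGH16}, it suffices to preserve the lengths of $m=\tilde O(k/\delta)$ shortest paths (Section~\ref{sec:subquadratic}). The obstacle is that every two of them may meet. We follow each path from both ends, and stop once we have met $\Delta$ paths that are \emph{no longer than it}. Charging each meeting to the longer path shows that these initial segments meet $O(m\Delta)$ times in total.

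By a hitting set argument, there are about $m/\Delta$ \emph{hub} paths such that every interrupted segment meets a hub no longer than its own path. We put $O(1/\delta)$ portals on each hub, join all pairs of portals by shortest paths, and use these to replace the missing middle parts. A hub serves only paths at least as long as itself, so one set of portals is accurate enough for all of them. This is why no distance scales appear. Ignoring $\delta$ and logarithms, the number of meetings is $m\Delta+m(m/\Delta)^2+(m/\Delta)^4$, which is $O(m^{5/3})$ for $\Delta=m^{2/3}$ (Section~\ref{sec:hubs}).

\medskip
The proof needs no holes, slicing, Monge property or spread reduction. It uses planarity only through Theorems~\ref{thm:separator} and~\ref{thm:division}, and these are the only results quoted without proof.

\subsection{Related Work}

Several ingredients are borrowed. The reduction from terminals to few pairs is that of Cheung, Goranci and Henzinger~\cite{CGH16}, which builds on the distance oracles of Thorup~\cite{Tho04} and Klein~\cite{Kle02}. Bounding the size of a union of shortest paths through pairwise intersections goes back to~\cite{CE06,KNZ14}. Repeatedly compressing the pieces of an $r$-division is from~\cite{CKT22}. Chang and Conroy~\cite{CC25} do this with minors and small pieces, as we do, to speed up a construction that already has near-linear size. They also use the idea of rerouting a path that meets many shorter ones.

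Keeping a prefix and a suffix of a path, and routing the middle through a hitting set, is a familiar device for additive spanners; see Chechik~\cite{Che13}, Kavitha~\cite{Kav17} and Bodwin~\cite{Bod20}. What we add is Lemma~\ref{lem:core}, which applies this device to paths ordered by length, and the observation that so weak a bound already implies Theorem~\ref{thm:main}.

If the emulator need not be planar, size linear in $k$ for fixed $\eps$ follows from the tree covers of~\cite{CCL23}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. Vertices in different components are at distance $\infty$. A path may consist of a single vertex, and two paths \emph{meet} if they share a vertex. A \emph{branch vertex} of a graph is a vertex of degree at least three.

\paragraph{Emulators and minors.}
An \emph{instance} $(G,T)$ is a simple graph with a set of terminals. We modify instances by three operations:
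\begin{itemize}\itemsep=0pt
\item delete an edge;
\item delete a non-terminal together with its edges;
\item \emph{suppress} a non-terminal $v$ that has exactly two edges $uv$ and $vu'$, where $u\ne u'$; that is, replace $v$ and these edges by an edge $uu'$ of weight $w(uv)+w(vu')$.
\end{itemize}
Parallel edges may appear along the way. The result of any sequence of operations is a minor of $G$ that contains $T$, in which no terminal distance has decreased. We call it a \emph{$\delta$-minor} of $(G,T)$ if it is simple and no terminal distance has grown by a factor of more than $1+\delta$. In particular, a $\delta$-minor is a $\delta$-emulator in the sense of~\eqref{eq:emulator}.

\begin{observation}\label{obs:suppress}
Let $H$ be a subgraph of $G$ that contains $T$, has $\beta$ branch vertices, and is a $\delta$-emulator for $G$. Then a $\delta$-minor of $(G,T)$ of size at most $|T|+\beta$ can be computed from $H$ in polynomial time.
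\end{observation}

\begin{proof}
Starting from $H$, and for as long as possible, delete the heavier of two parallel edges, delete a non-terminal of degree at most one, or suppress a non-terminal. No step changes a terminal distance or raises a degree. Every non-terminal left at the end has degree at least three, so it was a branch vertex of $H$.
\end{proof}

\paragraph{Canonical shortest paths.}
Number the edges $e_1,e_2,\ldots$, give $e_j$ the cost $(w(e_j),2^j)$, and compare sums of costs lexicographically. All costs are positive, and distinct edge sets have distinct costs. So any two vertices in the same component are joined by a unique cheapest path, which we call \emph{canonical}. It is a shortest path, and Dijkstra's algorithm finds it in polynomial time. Subpaths of canonical paths are canonical. Hence, if two canonical paths meet, their intersection is a path.

\begin{observation}\label{obs:branch}
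Every branch vertex of the union of a family of canonical paths is an endpoint of $A\cap B$ for two paths $A,B$ of the family.
\end{observation}

\begin{proof}
Let $A$ be a path of the family through the branch vertex $v$. It uses at most two edges at $v$, so some path $B$ of the family uses an edge at $v$ that is not in $A$. Then $A\cap B$ contains $v$ and has at most one edge at $v$.
\end{proof}

\paragraph{Covers and separators.}
Let $Q$ be a shortest path in a connected graph, and let $t$ be a vertex of the graph. An \emph{$\eta$-cover} of $t$ on $Q$ is a set $S\subseteq V(Q)$ such that for every $z\in V(Q)$, some $p\in S$ satisfies
\begin{equation}\label{eq:cover}
\dist(t,p)+\dist(p,z)\le(1+\eta)\cdot\dist(t,z).
\end{equation}

\begin{lemma}[Thorup~\cite{Tho04}, Klein~\cite{Kle02}]\label{lem:cover}
For every $\eta>0$, an $\eta$-cover of $t$ on $Q$ with at most $1+4/\eta$ vertices can be computed in polynomial time.
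\end{lemma}

\begin{proof}
Select a vertex $p_0$ of $Q$ closest to $t$, and let $D=\dist(t,p_0)$. Walk from $p_0$ to each end of $Q$ in turn. Select the current vertex $z$ whenever~\eqref{eq:cover} fails for $z$ and the last vertex $p$ selected on this walk (initially $p_0$). The selected vertices form an $\eta$-cover.

The function $\phi(z)=\dist(t,z)-\dist(p_0,z)$ equals $D$ at $p_0$ and is at least $-D$ everywhere. If $z$ is selected right after $p$, then
\[
\phi(p)-\phi(z)=\dist(t,p)+\dist(p,z)-\dist(t,z)>\eta\cdot\dist(t,z)\ge\eta D.
\]
So if a walk makes $j\ge1$ selections, then $j\eta D<2D$, which forces $j<2/\eta$.
\end{proof}

\begin{theorem}[Lipton--Tarjan~\cite{LT79}; see {\cite[Lemma~2.3]{Tho04}}]\label{thm:separator}
Given a connected planar graph with non-negative vertex weights and a rooted spanning tree, one can find in linear time three tree paths starting at the root such that, after their vertices are deleted, every component has at most half of the total weight.
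\end{theorem}

\section{Emulators of Subquadratic Size}\label{sec:subquadratic}

This section and the next establish a weak version of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:subquadratic}
Given $0<\delta<1$ and a planar instance $(G,T)$ with $k\ge2$, one can compute a $\delta$-minor of $(G,T)$ of size
$O\big(k^{5/3}\,\delta^{-7/3}\log^{7/3}(k/\delta)\big)$
in time polynomial in $n$ and $1/\delta$.
\end{theorem}

The saving over the quadratic bound comes from the following lemma, which we prove in Section~\ref{sec:hubs}. It does not assume planarity.

\begin{lemma}\label{lem:core}
Let $G$ be a graph, let $0<\eta<1$, and let $\mathcal M$ be a set of $m\ge2$ vertex pairs, each at finite distance. In time polynomial in $n$ and $1/\eta$, one can compute a subgraph $H$ of $G$, containing the vertices of all the pairs, such that
\begin{itemize}\itemsep=0pt
\item $\dist_H(u,v)\le(1+4\eta)\cdot\dist_G(u,v)$ for every $(u,v)\in\mathcal M$; and
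\item $H$ has $O\big(m^{5/3}\,\eta^{-2/3}\log^{2/3}m\big)$ branch vertices.
\end{itemize}
\end{lemma}

\subsection{The Algorithm and its Analysis}

We now prove Theorem~\ref{thm:subquadratic}. Set $\eta=\delta/6$. We first build a set $\mathcal M$ of pairs, following~\cite{CGH16}. It starts with the trivial pairs $(t,t)$ for $t\in T$. We then process each component $C$ of $G$ recursively. If $C$ has fewer than two terminals, we do nothing. Otherwise we call $C$ a \emph{region} and take the following steps.
\begin{enumerate}
\item Apply Theorem~\ref{thm:separator} to a shortest-path tree of $C$, with weight $1$ on terminals and $0$ elsewhere. This gives three \emph{separator paths}, each a shortest path in $C$.
\item For each separator path $Q$ and each terminal $t$ of $C$, compute an $\eta$-cover of $t$ on $Q$ in the graph $C$. Add $(t,p)$ to $\mathcal M$ for every $p$ in the cover.
\item For each separator path $Q$, list the vertices of all the covers on $Q$ in their order along $Q$. Add every pair of consecutive vertices of the list to $\mathcal M$.
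\item Delete the vertices of the separator paths from $C$, and process each remaining component.
\end{enumerate}
Finally, apply Lemma~\ref{lem:core} to $G$, $\eta$ and $\mathcal M$. The resulting subgraph $H$ contains $T$ because of the trivial pairs. Return the minor that Observation~\ref{obs:suppress} produces from $H$.

\paragraph{Size Bound.}
The number of terminals at least halves at each level of the recursion, so a terminal lies in at most $\log k$ regions. By Lemma~\ref{lem:cover}, it accounts for $O(1/\eta)$ pairs in each of them. Thus $2\le m=O(\delta^{-1}k\log k)$, and the output has size
\[
k+O\big(m^{5/3}\,\delta^{-2/3}\log^{2/3}m\big)=O\big(k^{5/3}\,\delta^{-7/3}\log^{7/3}(k/\delta)\big).
\]

\paragraph{Correctness.}
Let $P$ be a shortest path in $G$ between distinct terminals $s$ and $t$, and let $C$ be the deepest region that contains $P$. Then $P$ meets a separator path $Q$ of $C$ at some vertex $z$, since otherwise it would lie in a deeper region. Let $p$ and $p'$ be the vertices that~\eqref{eq:cover} provides for $z$ in the covers of $s$ and $t$ on $Q$. By the triangle inequality through $z$,
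\[
\dist_C(s,p)+\dist_C(p,p')+\dist_C(p',t)
\le(1+\eta)\big(\dist_C(s,z)+\dist_C(z,t)\big)=(1+\eta)\,w(P).
\]
Consider the sequence consisting of $s$, the listed vertices of $Q$ from $p$ to $p'$, and $t$. Every two consecutive terms form a pair of $\mathcal M$. Since $Q$ is a shortest path in $C$, their distances in $C$ add up to the left-hand side above, and their distances in $G$ are no larger. Lemma~\ref{lem:core} therefore gives
\[
\dist_H(s,t)\le(1+4\eta)(1+\eta)\,w(P)\le(1+\delta)\cdot\dist_G(s,t).
\]
So $H$ is a $\delta$-emulator, as Observation~\ref{obs:suppress} requires.

\paragraph{Running Time.}
There are at most $k\log k$ regions, and every step takes polynomial time. This proves Theorem~\ref{thm:subquadratic}.\qed

\section{Rerouting through Hubs: Proof of Lemma~\ref{lem:core}}\label{sec:hubs}

Let $P_1,\ldots,P_m$ be the canonical paths of the pairs in $\mathcal M$, numbered so that $w(P_1)\le\cdots\le w(P_m)$. Set
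\[
\Delta=\big\lceil(\eta^{-1}m\log m)^{2/3}\big\rceil.
\]

\paragraph{Stubs.}
Each path $P_i$ has two \emph{stubs}, one for each end. Walk along $P_i$ from that end, and stop at the first vertex at which the part walked so far meets at least $\Delta$ of the paths $P_1,\ldots,P_i$. That part is the stub, and we call it \emph{full}. If there is no such vertex, the stub is all of $P_i$. In either case,
\begin{equation}\label{eq:stub}
\text{a stub of $P_i$, without its last vertex, meets fewer than $\Delta$ of the paths $P_1,\ldots,P_i$.}
\end{equation}

\paragraph{Hubs.}
Say that $P_j$ \emph{serves} a stub of $P_i$ if $j\le i$ and $P_j$ meets the stub. We choose some of the paths as \emph{hubs}, so that every full stub is served by a hub. If $\Delta>m$, no stub is full and we choose none. Otherwise, we repeatedly choose the path that serves the most full stubs not yet served.

Every full stub is served by at least $\Delta$ of the $m$ paths. By averaging, each choice serves at least a $\Delta/m$ fraction of the remaining full stubs. After $h$ choices at most $2m\cdot e^{-h\Delta/m}$ remain, so there are $O((m/\Delta)\log m)$ hubs.

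\paragraph{Portals and links.}
On each hub $Q$ we choose \emph{portals} as follows. Start with one endpoint and walk along $Q$. Take a vertex whenever its distance from the previous portal exceeds $\eta\cdot w(Q)$, and finally take the other endpoint. This gives at most $2+1/\eta$ portals, and every vertex of $Q$ is within distance $\eta\cdot w(Q)$ along $Q$ of one of them.

A \emph{link} is the canonical path between two portals in the same component of $G$. The portals may lie on different hubs or on the same hub, and they may coincide. In particular, every hub is a link.

\medskip
We let $H$ be the union of all stubs and all links.

\paragraph{Size Bound.}
By the choice of $\Delta$, the number of portals is $O\big(m\log m/(\eta\Delta)\big)=O(\sqrt\Delta)$. So the number of links is $q=O(\Delta)$. Also $q=O(m)$, because $q=0$ when $\Delta>m$.

Stubs and links are canonical paths. By Observation~\ref{obs:branch}, every branch vertex $v$ of $H$ is one of the at most two endpoints of $A\cap B$, where each of $A$ and $B$ is a stub or a link.
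\begin{itemize}
\item Suppose $A$ or $B$ is a link. There are at most $q(q+2m)=O(m\Delta)$ such pairs.
\item Suppose $A$ is a stub of $P_i$ and $B$ is a stub of $P_j$, named so that $j\le i$. Fix one of the $2m$ choices of $A$. If $v$ is not the last vertex of $A$, then~\eqref{eq:stub} leaves fewer than $\Delta$ choices of $j$, hence fewer than $2\Delta$ choices of $B$ and fewer than $4\Delta$ choices of $v$. This case contributes at most $2m(1+4\Delta)$ vertices.
\end{itemize}
Altogether $H$ has $O(m\Delta)=O\big(m^{5/3}\,\eta^{-2/3}\log^{2/3}m\big)$ branch vertices.

\paragraph{Correctness.}
Let $P_i$ have endpoints $u,v$ and weight $\ell$. If its two stubs meet, then $P_i\subseteq H$ and we are done. Otherwise neither stub is all of $P_i$, so both are full. The stub at $u$ therefore contains a vertex $x$ of a hub that serves it, and the stub at $v$ contains such a vertex $y$. The vertices $u,x,y,v$ appear on $P_i$ in this order.

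Both hubs have index at most $i$, and hence weight at most $\ell$. Both are contained in $H$. So there are portals $p$ and $p'$ with $\dist_H(x,p)\le\eta\ell$ and $\dist_H(y,p')\le\eta\ell$. The link between them has weight $\dist_G(p,p')\le\dist_G(x,y)+2\eta\ell$. Going from $u$ to $v$ by way of $x,p,p',y$, we get
\[
\dist_H(u,v)\le\dist_G(u,x)+\eta\ell+\big(\dist_G(x,y)+2\eta\ell\big)+\eta\ell+\dist_G(y,v)=(1+4\eta)\,\ell.
\]

\paragraph{Running Time.}
We have $m\le n^2$. The construction computes $O(m)$ canonical paths, scans them, and makes at most $m$ greedy choices, all in deterministic polynomial time. This proves Lemma~\ref{lem:core}.\qed

\section{Emulators of Linear Size}\label{sec:linear}

We first use Theorem~\ref{thm:subquadratic} to halve a planar graph, and then iterate.

\subsection{Halving the Graph}

An \emph{$r$-division} of $G$ is a collection of non-empty edge-disjoint subgraphs, called \emph{pieces}, whose union is $G$ and which have at most $r$ vertices each. A \emph{boundary vertex} is a vertex that lies in more than one piece.

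\begin{theorem}[Frederickson~\cite{Fre87}; linear time by~\cite{Goo95,KMS13}]\label{thm:division}
There is an integer $c\ge1$ with the following property. Given an $n$-vertex planar graph and an integer $r\ge c$, one can compute deterministically in $O(n)$ time an $r$-division in which the numbers of boundary vertices of the pieces sum to at most $cn/\sqrt r$.
\end{theorem}

The usual statement divides a triangulated graph into $O(n/r)$ pieces, each with $O(r)$ vertices and $O(\sqrt r)$ boundary vertices. To get the form above, triangulate the graph, apply that statement with $r$ scaled by a constant, discard the added edges, and keep every other edge in just one piece. If $n\le r$, use a single piece.

\begin{lemma}\label{lem:halve}
Given $0<\delta<1$ and a planar instance $(G,T)$, one can compute a $\delta$-minor of $(G,T)$ of size at most $n/2+O(k/\delta^8)$ in $O(n/\delta^{O(1)})$ time.
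\end{lemma}

\begin{proof}
Let $\lambda=\lceil c^*/\delta^8\rceil$ for a large absolute constant $c^*$. Apply Theorem~\ref{thm:division} with $r=(2c\lambda)^2$. For each piece $R$, let $U_R$ consist of the terminals and the boundary vertices in $R$. A terminal that is not a boundary vertex lies in only one piece, so
\begin{equation}\label{eq:boundary}
\sum_R|U_R|\le k+\frac{cn}{\sqrt r}=k+\frac{n}{2\lambda}.
\end{equation}
For each piece we compute a $\delta$-minor $R'$ of $(R,U_R)$ of size at most $\lambda b$, where $b=|U_R|$.
\begin{itemize}
\item If $b\le1$, delete all vertices outside $U_R$.
\item If $b\ge r/\lambda$, take $R'=R$.
\item Otherwise $2\le b<r/\lambda=4c^2\lambda$, and we apply Theorem~\ref{thm:subquadratic}. Since $1/\delta\le\lambda^{1/8}$, the size of $R'$ is
\[
b\cdot O\big(\lambda^{2/3}\cdot\lambda^{7/24}\cdot\log^{7/3}\lambda\big)=b\cdot O\big(\lambda^{23/24}\log^{7/3}\lambda\big).
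\]
The hidden constant does not depend on $c^*$, so this is at most $\lambda b$ once $c^*$ is large enough.
\end{itemize}
Let $G'$ be the union of the graphs $R'$, keeping only a lightest edge from each set of parallel edges. By~\eqref{eq:boundary}, its size is at most $\lambda k+n/2$.

The pieces are edge-disjoint, and a vertex of $R$ outside $U_R$ is a non-terminal of $G$ whose edges all lie in $R$. So the operations that turn each $R$ into $R'$ can be carried out in $G$, and $G'$ arises from $(G,T)$ by the operations of Section~\ref{sec:prelim}.

Now take a shortest path in $G$ between two terminals, and cut it into maximal subpaths whose edges lie in a single piece. A subpath in $R$ has both ends in $U_R$, so $R'$ joins these ends by a path at most $1+\delta$ times as long. Hence $G'$ is a $\delta$-minor of $(G,T)$.

There are at most $n+cn/\sqrt r=O(n)$ pieces, and each takes time $\poly(r,1/\delta)=\poly(1/\delta)$.
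\end{proof}

\subsection{Iterating: Proof of Theorem~\ref{thm:main}}

Let $L=\lceil\log(n/k)\rceil$ and $G_0=G$. For $i=1,\ldots,L$, obtain $G_i$ by applying Lemma~\ref{lem:halve} to $(G_{i-1},T)$ with parameter
\[
\delta_i=\frac{\eps}{8\cdot\min\{i,\;L+1-i\}^2}.
\]
Return $G_L$. The error allowance is largest in the first rounds, which dominate the running time, and in the last rounds, which determine the size.

\paragraph{Size Bound.}
Write $n_i=|V(G_i)|$. Unrolling $n_i\le n_{i-1}/2+O(k/\delta_i^8)$ gives
\begin{equation}\label{eq:unroll}
n_i\le\frac{n}{2^i}+O(k)\cdot\sum_{j=1}^{i}\frac{2^{j-i}}{\delta_j^8}.
\end{equation}
Take $i=L$ and substitute $h=L+1-j$, so that $1/\delta_j\le8h^2/\eps$. Then
\[
n_L\le k+O(k/\eps^8)\cdot\sum_{h\ge1}\frac{h^{16}}{2^{h}}=O(k/\eps^8).
\]

\paragraph{Correctness.}
Every $G_i$ is a minor of $G$ that contains $T$, so it is planar and the next round applies. Terminal distances never decrease. Since $\sum_i\delta_i\le2\cdot(\eps/8)\cdot(\pi^2/6)<\eps/2$, they grow by a factor of at most $\prod_i(1+\delta_i)\le e^{\eps/2}\le1+\eps$.

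\paragraph{Running Time.}
For $1\le j\le i\le L$ we have $1/\delta_j\le8i^2/\eps$ and $k\le2n/2^L\le2n/2^i$. So~\eqref{eq:unroll} gives $n_i=O\big(n\,2^{-i}\,i^{16}/\eps^8\big)$. Round $i$ takes $O\big(n_{i-1}/\delta_i^{O(1)}\big)$ time, so the total time is
\[
O(n)\cdot\sum_{i\ge1}\frac{(i/\eps)^{O(1)}}{2^{i}}=O\big(n/\eps^{O(1)}\big).
\]
All steps are deterministic. This proves Theorem~\ref{thm:main}.\qed

\end{document}
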